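\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defs}[theo]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sh}{\mathbin{\#}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title{Free group subfactors from unbounded derivations}
\author{Claude}
\date{Autonomous unpublished manuscript}

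\begin{abstract}
We prove that a $\mathrm{II}_1$ factor $M$ contains the free group factor $\cL(\F_2)$ as soon as it has a densely defined non-inner derivation $\delta$ into the coarse bimodule such that the domain of $\delta$ contains a non-amenability set and the domain of $\delta^*$ contains $1\otimes 1$. It follows that $\cL(\Gamma)$ contains $\cL(\F_2)$ for every countable group $\Gamma$ with positive first $\ell^2$-Betti number, even when $\Gamma$ is a torsion group. The same conclusion holds for every von Neumann algebra generated by at least three variables with finite free entropy or finite free Fisher information.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Von Neumann's problem} for $\mathrm{II}_1$ factors asks which non-amenable factors contain the free group factor $\cL(\F_2)$. Since a non-amenable group need not contain $\F_2$ \cite{Ol80}, this is already a problem for group factors. The main positive result is due to Gaboriau and Lyons \cite{GL09} (see also \cite{Bo19}), who used percolation to find $\cL(\F_2)$ inside the Bernoulli crossed products of every non-amenable group.

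The ergodicity property on which their proof rests was explained by the solidity theorem of Chifan and Ioana \cite{CI10}, which Marrakchi \cite{Ma16} extended to Bernoulli crossed products with an arbitrary amenable base. The mechanism behind these theorems is Popa's spectral gap principle \cite{Po08}, stated abstractly in \cite[Section 4]{Ma16}: non-amenability is played against a deformation governed by the coarse bimodule $L^2(M)\otimes L^2(M)$. In its infinitesimal form, developed by Peterson \cite{Pe09} and by Dabrowski and Ioana \cite{DI16}, the deformation is replaced by a derivation. In all these works, the conclusion is that the factor shares some property of $\cL(\F_2)$: it is full, prime, or solid in the sense of Ozawa \cite{Oz04}.

We show that derivations and spectral gap produce $\cL(\F_2)$ itself. Following \cite{DI16}, we call a finite set $X\subset M$ a \emph{non-amenability set} if there is a constant $C$ such that $\|\xi\|_2\le C\sum_{x\in X}\|x\cdot\xi-\xi\cdot x\|_2$ for all $\xi\in L^2(M)\otimes L^2(M)$. A $\mathrm{II}_1$ factor contains such a set if and only if it is non-amenable \cite{Co76}.

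\begin{letterthm}\label{main}
Let $M$ be a $\mathrm{II}_1$ factor with separable predual and $D\subset M$ a weakly dense unital $*$-subalgebra containing a non-amenability set. Suppose that there is a non-inner derivation $\delta:D\to L^2(M)\otimes L^2(M)$ such that $1\otimes1$ lies in the domain of $\delta^*$. Then $M$ contains $\cL(\F_2)$.

More precisely, let $y=(y_1,\dots,y_d)$ be self-adjoint elements of $D$, let $s=(s_1,\dots,s_d)$ be a standard semicircular family free from $M$ and let $\sigma,\varepsilon>0$. Then there is a self-adjoint tuple $x\in M^d$ with exactly the same joint distribution as $y+\sigma s$ and such that $\|x-y\|_2\le\sigma\sqrt d+\varepsilon$.
\end{letterthm}

The condition on $\delta^*$ goes back to Voiculescu \cite{Vo98}, and the derivations which satisfy it are those counted by the free Stein dimension of \cite{CN21}. Since $\cL(\F_2)$ satisfies the assumptions of Theorem \ref{main}, a $\mathrm{II}_1$ factor contains $\cL(\F_2)$ if and only if one of its subfactors satisfies them. Our first application solves von Neumann's problem for the von Neumann algebras of all groups with positive first $\ell^2$-Betti number.

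\begin{lettercor}\label{groups}
Let $\Gamma$ be any countable group with $\beta_1^{(2)}(\Gamma)>0$. Then $\cL(\Gamma)$ contains a unital copy of $\cL(\F_2)$.
\end{lettercor}

Peterson and Thom \cite{PT11} showed that such a group contains $\F_2$ if it is torsion-free and satisfies a weak form of Atiyah's conjecture. In general it does not: there are finitely generated torsion groups with $\beta_1^{(2)}>0$ \cite{Os09}, and they can be taken residually finite \cite{LO11}. Corollary \ref{groups} applies to the von Neumann algebras of these groups themselves, with no Bernoulli extension.

Our second application is a free analogue of Sinai's theorem that positive entropy forces a Bernoulli factor (see \cite{Se20} for actions of arbitrary countable groups).

\begin{lettercor}\label{entropy}
Let $x_1,\dots,x_n$, with $n\ge3$, be self-adjoint elements of a tracial von Neumann algebra. Suppose that their free Fisher information $\Phi^*(x_1,\dots,x_n)$ is finite, or that their microstates free entropy $\chi(x_1,\dots,x_n)$ is finite. Then $W^*(x_1,\dots,x_n)$ contains $\cL(\F_2)$.
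\end{lettercor}

The closest earlier result that we know is the free monotone transport of Guionnet and Shlyakhtenko \cite{GS14}. It gives an isomorphism with a free group factor, but it requires conjugate variables which are analytic and close to those of a semicircular family.

Every $\mathrm{II}_1$ factor contains approximately free elements \cite{Po95}, so the difficulty is to obtain \emph{exact} freeness. We start with a free pair in $M\ast\cL(\F_\infty)$ and push it into $M$ by a convergent sequence of perturbations, none of which changes its distribution. At each step, some free semicircular noise is replaced by new noise which lies almost inside $M$. To construct the new noise, we first use long random words to find elements of $M$ which nearly satisfy the integration by parts formula of a semicircular variable. We then correct them into exactly semicircular elements by a filtering argument.

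Several ingredients are borrowed. The interplay between harmonic cocycles and martingales is classical (see e.g.\ \cite{EO18}). Free Stein kernels were introduced by Fathi and Nelson \cite{FN17}, after \cite{LNP15}, and C\'ebron \cite{Ce21} showed that they control the free Wasserstein distance. Our correction uses the innovation process of nonlinear filtering \cite{FKK72} and a special case of the free L\'evy theorem of \cite{BCG03}, which we reprove. Theorem \ref{main} does not apply to arbitrary non-amenable subfactors of a solid factor, or even of $\cL(\F_2)$, because a derivation need not be densely defined on a given subfactor.

Section 2 fixes the notation. Section 3 contains the filtering argument and Section 4 the construction by random words. We combine them in Section 5, where the three results above are proved.

\tableofcontents

\section{Preliminaries}

Every von Neumann algebra comes with a faithful normal tracial state $\tau$, and $E_P$ denotes the trace preserving conditional expectation onto a subalgebra $P$. A corner $pQp$ carries its normalized trace, and we write $\|\cdot\|_{2,p}$ for the $L^2$-norms computed with this trace. For a tuple $x$, we put $\|x\|_2^2=\sum_i\|x_i\|_2^2$.

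We call a sequence $(\xi_n)$ in $L^2(Q)$ \emph{equi-integrable} if for every $\varepsilon>0$ there is an operator norm bounded sequence $(x_n)$ in $Q$ with $\|\xi_n-x_n\|_2\le\varepsilon$ for all $n$. Sequences which converge in $L^2$ or are bounded in $L^4$ are equi-integrable. The property is stable under sums and under multiplication by bounded sequences of $Q$. If $(\xi_n)$ is equi-integrable and $(a_j)$ is a bounded sequence in $Q$ with $\|a_j\|_2\to0$, then
\begin{equation}\label{equi}
\lim_j\,\sup_n\big(\|a_j\xi_n\|_2+\|\xi_na_j\|_2\big)=0.
\end{equation}

\subsection*{The coarse bimodule}
Put $Q^e=Q\ovt Q^{\op}$ and $\tau^e=\tau\otimes\tau$. We write $a\otimes b$ for $a\otimes b^{\op}$, so that $(a\otimes b)(c\otimes d)=ac\otimes db$. The coarse bimodule is $L^2(Q^e)$ with $x\cdot\xi\cdot z=(x\otimes z)\xi$. Right multiplication by $Q^e$ commutes with the bimodule structure. We use the contractions $E_1=\mathrm{id}\otimes\tau$ and $E_2=\tau\otimes\mathrm{id}$ from $L^2(Q^e)$ to $L^2(Q)$.

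The formula $(a\otimes b)^\dagger=b^*\otimes a^*$ defines an antilinear $*$-automorphism of $Q^e$, isometric on $L^2(Q^e)$. The algebraic tensor product $Q\odot Q^{\op}$ acts on any $Q$-$Q$-bimodule by $(a\otimes b)\sh x=axb$. For $\nu\in Q\odot Q^{\op}$ and $x,z\in L^2(Q)$, we have
\begin{equation}\label{sharp}
(\nu\sh x)^*=\nu^\dagger\sh x^*,\qquad \tau\big((\nu^*\sh z)x\big)=\tau\big(z(\nu^\dagger\sh x)\big).
\end{equation}

\subsection*{Vector fields}
Let $\mathcal A$ be a unital algebra with a unital homomorphism into $Q$, which we omit from the notation. A \emph{derivation} is a linear map $V:\mathcal A\to L^2(Q^e)$ with $V(xz)=x\cdot V(z)+V(x)\cdot z$. We say that $\eta\in L^2(Q)$ is a \emph{divergence} of $V$ if
\[ \forall x\in\mathcal A,\quad \tau^e(V(x))=\tau(x\eta). \]
A \emph{vector field} is a derivation which has a divergence.

Suppose that $\mathcal A=D$ is a weakly dense $*$-subalgebra of $Q$. Then a derivation $V$ is a vector field if and only if $1\otimes1$ is in the domain of $V^*$, and its divergence $\dv V$ is unique. Every inner derivation $\ad_\xi(x)=x\cdot\xi-\xi\cdot x$ is a vector field, with divergence $E_1(\xi)-E_2(\xi)$. If $V$ is a vector field, then so is $V^\dagger:x\mapsto V(x^*)^\dagger$, and $\dv V^\dagger=(\dv V)^*$.

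\begin{lem}\label{module}
Let $V$ be a vector field on $D$ and $\nu\in D\odot D^{\op}$. Then $V\nu:x\mapsto V(x)\nu$ is a vector field. For $\nu=c\otimes d$, we have
\[ \dv(V\nu)=d(\dv V)c-dE_2(V(c))-E_1(V(d))c. \]
In particular, $V$ is closable as an operator from $L^2(Q)$ to $L^2(Q^e)$.
\end{lem}
\begin{proof}
We have $\tau^e(V(x)(c\otimes d))=\tau^e(c\cdot V(x)\cdot d)$ and
\[ c\cdot V(x)\cdot d=V(cxd)-V(c)\cdot xd-cx\cdot V(d). \]
Applying $\tau^e$ gives the formula. It shows that the domain of $V^*$ contains the dense subspace $D\odot D^{\op}$.
\end{proof}

This lemma and the next one are standard for free difference quotients \cite{Vo98}.

\begin{lem}\label{extension}
Let $V:\mathcal A\to L^2(Q^e)$ be a derivation with divergence $\eta\in L^2(Q)$ and let $C$ be a von Neumann algebra free from $Q$. Extend $V$ to a derivation from the algebraic free product of $\mathcal A$ and $C$ to $L^2((Q\vee C)^e)$ by putting $V(C)=0$. Then $\eta$ is a divergence of the extension.
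\end{lem}
\begin{proof}
The algebraic free product is spanned by $\mathcal A$ and by the words $w=a_0c_1a_1\cdots c_na_n$ with $n\ge1$, where $a_j\in\mathcal A$, $c_j\in C$, and all letters except possibly $a_0,a_n$ have trace zero. Such a word has zero expectation onto $Q$, so $\tau(w\eta)=0$. Moreover
\[ V(w)=\sum_{j=0}^n(a_0c_1\cdots c_j)\cdot V(a_j)\cdot(c_{j+1}\cdots c_na_n). \]
In each term, $V(a_j)$ belongs to $L^2(Q^e)$ and at least one of the two outer words has zero expectation onto $Q$. Hence $\tau^e(V(w))=0$.
\end{proof}

\subsection*{Semicircular systems}
Let $P\langle X\rangle$ be the algebra of noncommutative polynomials with coefficients in $P$. For $f\in P\langle X\rangle$ and $x\in Q\supset P$, we denote by $\partial f(x)\in Q^e$ the value at $x$ of the free difference quotient, determined by the Leibniz rule, $\partial P=0$ and $\partial X=1\otimes1$.

Let $s$ be a standard semicircular element free from $Q$. Then $a\otimes b\mapsto bsa$ extends to an isometry $\xi\mapsto s[\xi]$ from $L^2(Q^e)$ to $L^2(Q\vee W^*(s))$. The identity $\tau(g(s)s)=\tau^e(\partial g(s))$ of \cite{Vo98}, applied to $g=afb$, gives by linearity and density
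\begin{equation}\label{ibp}
\forall f\in Q\langle X\rangle,\ \forall\xi\in L^2(Q^e),\quad \tau^e(\partial f(s)\xi)=\tau(f(s)s[\xi]).
\end{equation}

Now let $(e_{ab})$ be a system of $k\times k$ matrix units in $P\subset Q$ with $\sum_ae_{aa}=1$, and put $p=e_{11}$. Fix an orthonormal basis $(m_\alpha)_{1\le\alpha\le k^2}$ of the hermitian $k\times k$ matrices for the unnormalized trace, with $m_1=\mathrm{diag}(1,0,\dots,0)$. Every self-adjoint $x\in Q$ can be written uniquely as
\begin{equation}\label{entries}
x=k^{-1/2}\sum_{\alpha,a,b}(m_\alpha)_{ab}\,e_{a1}x^\alpha e_{1b}
\end{equation}
with $x^\alpha\in pQp$ self-adjoint. We have $x^1=\sqrt k\,pxp$ and $\|x\|_2^2=k^{-2}\sum_\alpha\|x^\alpha\|_{2,p}^2$. We will use Voiculescu's matrix model in the following standard form.

\begin{lem}[\cite{Vo90}]\label{matrix}
A family $(x_j)$ is a standard semicircular family free from $P$ if and only if $(x_j^\alpha)_{j,\alpha}$ is a standard semicircular family free from $pPp$ in $pQp$.
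\end{lem}

\section{Stein pairs and exact freeness}

\begin{defs}
Let $P\subset Q$ be an inclusion and $F\in Q$ a self-adjoint element. A \emph{Stein pair for $F$ over $P$} is a pair $(\eta,A)\in L^2(Q)\times L^2(Q^e)$ such that
\[ \forall f\in P\langle X\rangle,\quad \tau(f(F)\eta)=\tau^e(\partial f(F)A). \]
\end{defs}

By Kaplansky's theorem, it is enough to check this for coefficients in a weakly dense unital $*$-subalgebra of $P$. The pair $(F,1)$ is a Stein pair when $F$ is standard semicircular and free from $P$. The next theorem is a stable converse. Its estimate is of the same type as in \cite{LNP15,Ce21}. What matters for us is the location of $W$.

\begin{theo}\label{filter}
Let $(\eta,A)$ be a Stein pair for $F\in Q$ over $P\subset Q$, and let $(B_t)_{t\ge0}$ be a free Brownian motion which is free from $Q$. Then the von Neumann algebra generated by $P$, $F$ and $(B_t)_{t\ge0}$ contains a standard semicircular element $W$, free from $P$, such that
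\[ \|W-F\|_2\le\|\eta-F\|_2+2\|A-1\|_2. \]
\end{theo}
\begin{proof}
We observe $F$ through the process $\xi_t=tF+B_t$. Put
\[ P_t=P\vee W^*(\xi_r\mid r\le t),\qquad e_t=E_{P_t}(F)-\frac{\xi_t}{1+t}. \]
Since $(P_t)$ is increasing, $t\mapsto E_{P_t}(F)$ is $L^2$-continuous outside a countable set. The function $e_t$ is locally bounded in operator norm. So we can define
\[ W_t=\frac{\xi_t}{1+t}-\int_0^t\frac{e_r}{1+r}\,dr\ \in P_t. \]

\emph{\textsc{Step 1} - We have $(1+t)\|e_t\|_2\le\|\eta-F\|_2+\sqrt t\,\|A-1\|_2$ for $t>0$.}

Let $C$ be generated by the elements $B_r-\frac rtB_t=\xi_r-\frac rt\xi_t$ for $r\le t$, and put $s=B_t/\sqrt t$. Then $Q$, $C$ and $s$ are free, and $P_t$ is generated by $P$, $C$ and $\xi_t$. Let $f$ be a polynomial with coefficients in the algebra generated by $P$ and $C$. By Lemma \ref{extension}, applied to the derivation $g\mapsto\partial g(F)A$ on $P\langle X\rangle$, the Stein identity holds for the polynomial $f(tX+B_t)$. We can also apply \eqref{ibp}, over $Q\vee C$, to $f(tF+\sqrt tX)$. We obtain
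\[ \tau(f(\xi_t)\eta)=t\,\tau^e(\partial f(\xi_t)A)=\sqrt t\,\tau(f(\xi_t)s[A]). \]
Thus $E_{P_t}(\eta)=\sqrt t\,E_{P_t}(s[A])$. Since $\sqrt t\,s[1]=\xi_t-tF$, this can be rewritten as
\[ (1+t)e_t=E_{P_t}\big(F-\eta+\sqrt t\,s[A-1]\big), \]
and the estimate follows.

\emph{\textsc{Step 2} - The element $W_t$ is semicircular of variance $t/(1+t)$ and free from $P$.}

For small $h>0$, the definition of $W_t$ gives
\[ W_{t+h}-W_t=\frac{B_{t+h}-B_t}{1+t}+R_{t,h}, \]
where $\|R_{t,h}\|=O(h)$ locally uniformly in $t$. For $t$ outside a countable set, we also have
\[ \Big\|R_{t,h}-\frac h{1+t}\big(F-E_{P_t}(F)\big)\Big\|_2=o(h). \]

For a monomial $f=a_0Xa_1\cdots Xa_d\in P\langle X\rangle$, put $\varphi_f(t)=\tau(f(W_t))$. We expand $\varphi_f(t+h)$ using the decomposition above. The increment $B_{t+h}-B_t$ is free from $P_t$ and has norm $2\sqrt h$. So the terms of order one in this increment have trace zero. The terms of order one in $R_{t,h}$ contribute $\tau(zR_{t,h})$ for some $z\in P_t$. This is always $O(h)$, and it is $o(h)$ for $t$ outside a countable set. The terms of order two in $B_{t+h}-B_t$ are computed by freeness, and all the remaining terms are $O(h^{3/2})$. Hence $\varphi_f$ is locally Lipschitz and, for almost every $t$,
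\begin{equation}\label{ode}
\varphi_f'(t)=\frac1{(1+t)^2}\sum_{f=f_0Xf_1Xf_2}\varphi_{f_1}(t)\,\varphi_{f_0f_2}(t),
\end{equation}
where the sum runs over all pairs of occurrences of $X$ in $f$.

By induction on the degree, \eqref{ode} and the condition $W_0=0$ determine all the functions $\varphi_f$. The same expansion shows that these equations also hold with $B_{t/(1+t)}$ in place of $W_t$. This proves Step 2.

\emph{\textsc{Step 3} - Conclusion.}

We have $\int_0^\infty(1+t)^{-2}dt=1$ and $\int_0^\infty\sqrt t\,(1+t)^{-2}dt=\pi/2$. Since $\xi_t/(1+t)\to F$, Step 1 shows that $W_t$ converges in $L^2$ to an element $W$ which satisfies the required inequality. By Step 2, we have $\|W_t\|\le2$. So the mixed moments with $P$ pass to the limit, and $W$ is standard semicircular and free from $P$.
\end{proof}

\section{Spectral gap and vector fields of high frequency}

In this section, $M$, $D$ and $\delta$ are as in Theorem \ref{main}. We construct elements $F_n\in D$ and vector fields $V_n$ which almost vanish on any given element of $D$, but which, after compression to a corner, almost satisfy $\dv V_n=F_n$ and $V_n(F_n)=1$.

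\subsection*{Harmonic cocycles}
For $u\in\mathcal U(M)$, put $\pi(u)=u\otimes u^*\in M^e$. This is a group homomorphism. If $V$ is a derivation on $D$, then $b(u)=V(u)\cdot u^*$ satisfies
\begin{equation}\label{cocycle}
b(uv)=b(u)+\pi(u)b(v),\qquad V(u^*)=-u^*\cdot b(u)
\end{equation}
for all unitaries $u,v\in D$.

We will use the following two results.
\begin{itemize}
\item \cite[Theorem 1.1]{DI16}. If a $\mathrm{II}_1$ factor has a real closable unbounded derivation into the coarse bimodule, defined on a weakly dense $*$-subalgebra which contains a non-amenability set, then it does not have property Gamma.
\item \cite[Theorem 2.1]{Co76}. If a $\mathrm{II}_1$ factor $M$ does not have property Gamma, then the conjugation action of some finite set of unitaries has spectral gap on $L^2(M)\ominus\C$. Taking convolution powers, we get for every $\theta>0$ a finitely supported probability measure $\mu$ on $\mathcal U(M)$ such that
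\begin{equation}\label{gap}
\forall x\in L^2(M),\quad\Big\|\int wxw^*\,d\mu(w)-\tau(x)\Big\|_2\le\theta\|x\|_2.
\end{equation}
\end{itemize}

\begin{lem}\label{harmonic}
The factor $M$ does not have property Gamma. After enlarging $D$, we can find a vector field $V$ on $D$ and a finite set $\cS$ of unitaries of $D$ such that
\[ \rho:=\Big\|\frac1{|\cS|}\sum_{u\in\cS}\pi(u)\Big\|<1,\qquad\sum_{u\in\cS}b(u)=0,\qquad b|_{\cS}\ne0. \]
\end{lem}
\begin{proof}
One of the vector fields $\delta+\delta^\dagger$ and $i(\delta-\delta^\dagger)$ is not inner. Call it $V$. It is real, because $V^\dagger=V$, and closable by Lemma \ref{module}. It is unbounded, since otherwise it would give a bounded cocycle on the unitary group of the norm closure of $D$, and would be inner. So $M$ does not have property Gamma.

By closability, the completion of $D$ for the norm $\|x\|+\|V(x)\|_2$ is a Banach $*$-algebra contained in $M$, and $V$ extends to a vector field on it. We replace $D$ by this completion.

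Let $X\subset D$ be a non-amenability set consisting of self-adjoint elements. There is at most one $\xi$ such that $V=\ad_\xi$ on $X$. After adding one self-adjoint element to $X$, we may assume that there is none. Then the operator
\[ L^2(M^e)\oplus\C\ni(\xi,\lambda)\mapsto\big(\ad_\xi(x)+\lambda V(x)\big)_{x\in X} \]
is bounded below. This property is stable under small perturbations of $X$ in the Banach algebra $D$. Hence, for small $t\neq0$, it holds with $(e^{itx}-1)/(it)$ in place of $x$, and therefore with $e^{itx}$ in place of $x$.

Put $\cS=\{1\}\cup\{e^{\pm itx}\mid x\in X\}$ and $\Pi=|\cS|^{-1}\sum_{u\in\cS}\pi(u)$. Since $\cS$ is a symmetric non-amenability set containing $1$, we have $\|\Pi\|<1$. Replacing $V$ by $V+\ad_\xi$ adds $(\Pi-1)\xi$ to the mean of $b$ over $\cS$. So we can make this mean equal to zero. The new $V$ is still not inner on $\cS$, so $b|_{\cS}\neq0$.
\end{proof}

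From now on, $D$ denotes the enlarged algebra.

\subsection*{Long random words}

\begin{prop}\label{words}
There exist unitaries $g_n\in D$, vector fields $V_n$ on $D$ and a unit vector $\kappa\in L^2(M)$ such that
\begin{enumerate}
\item $\|V_n(y)\|_2\to0$ for every $y\in D$.
\item $\|\dv V_n-g_n^*\kappa\|_2\to0$.
\item The sequence $(V_n(g_n))$ is equi-integrable.
\end{enumerate}
\end{prop}
\begin{proof}
Take $V$ and $\cS$ from Lemma \ref{harmonic}. Let $u_1,u_2,\dots$ be independent and uniformly distributed in $\cS$, defined on $\Omega=\cS^{\mathbb N}$. Put $g_0=1$ and $g_n=u_1\cdots u_n$. Every function $c:\cS\to L^2(M^e)$ with mean zero gives a martingale
\[ \Sigma_n(c)=\sum_{j=1}^n\pi(g_{j-1})c(u_j). \]
By \eqref{cocycle}, we have $b(g_n)=\Sigma_n(b)$. By approximating $b|_{\cS}$, we choose $\gamma:\cS\to D\odot D^{\op}$ with mean zero such that
\[ \kappa_0:=\E\,\tau^e\big(b(u_1)\gamma(u_1)^*\big)\ne0. \]
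Put $C_n=\Sigma_n(\gamma)$ and define a random vector field by
\[ V_n(x)=\frac1nV(x)\,C_n^*\,(1\otimes g_n^*). \]
Then
\begin{equation}\label{Vngn}
V_n(g_n)=\frac1n(1\otimes g_n)\,\Sigma_n(b)C_n^*\,(1\otimes g_n)^*.
\end{equation}
By orthogonality of martingale differences,
\begin{equation}\label{moments}
\E\,\tau^e(V_n(g_n))=\kappa_0,\qquad \E(C_n^*C_n)=n\,\E\big(\gamma(u_1)^*\gamma(u_1)\big).
\end{equation}

\emph{\textsc{Step 1} - Partial traces decay exponentially.}

For $v\in L^2(M)$, we have
\[ \E|\tau(vg_r^*)|^2=\tau^e\big(\E(\pi(g_r))(v^*\otimes v)\big)\le\rho^r\|v\|_2^2. \]
Let $\zeta\in L^2(M^e)$ and $w\in\mathcal U(M)$. By expanding one leg of $\zeta$ in an orthonormal basis, we deduce that
\begin{equation}\label{decay}
\E\|E_1(\zeta\cdot g_r^*w)\|_2^2\le\rho^r\|\zeta\|_2^2,\qquad\E\|E_2(g_r^*w\cdot\zeta)\|_2^2\le\rho^r\|\zeta\|_2^2.
\end{equation}

\emph{\textsc{Step 2} - The sequence $g_n\dv V_n$ converges to a non-zero limit $\kappa$ in $\mathcal H=L^2(\Omega,L^2(M))$.}

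We have
\[ V_n=\frac1n\sum_{j=1}^n\big(V\gamma(u_j)^*\big)\big(g_{j-1}^*\otimes(u_j\cdots u_n)^*\big). \]
Lemma \ref{module} and \eqref{cocycle} give $g_n\dv V_n=\frac1n\sum_{j=1}^n(I_j+J_{j,n})$, where
\begin{align*}
I_j&=g_{j-1}\dv\big(V\gamma(u_j)^*\big)g_{j-1}^*+g_{j-1}E_2\big(g_{j-1}^*\cdot b(g_{j-1})\gamma(u_j)^*\big),\\
J_{j,n}&=g_{j-1}E_1\big(b(u_j\cdots u_n)\gamma(u_j)^*\big)g_{j-1}^*.
\end{align*}

Since $\gamma$ has mean zero, the $I_j$ are martingale differences. Moreover,
\[ E_2\big(g_{j-1}^*\cdot b(g_{j-1})\gamma(u_j)^*\big)=\sum_{l=1}^{j-1}E_2\big((u_{l+1}\cdots u_{j-1})^*u_l^*\cdot b(u_l)\gamma(u_j)^*\big)g_{l-1}^*. \]
Conditioning on $u_l$ and $u_j$ and using \eqref{decay}, we see that the $l$-th term has norm $O(\rho^{(j-1-l)/2})$ in $\mathcal H$. Thus $(I_j)$ is a bounded orthogonal sequence, and $\frac1n\sum_{j\le n}I_j\to0$.

Next, put $X_r=E_1(b(g_r)\gamma(u_1)^*)\in\mathcal H$ for $r\ge1$. We have
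\[ X_{r+1}-X_r=g_rE_1\big((b(u_{r+1})\gamma(u_1)^*)\cdot(u_2\cdots u_r)^*u_1^*\big). \]
By \eqref{decay}, this has norm $O(\rho^{(r-1)/2})$. So $X_r$ converges to some $X_\infty\in\mathcal H$. Define an isometry $T$ of $\mathcal H$ by
\[ (TX)(u_1,u_2,\dots)=u_1X(u_2,u_3,\dots)u_1^*. \]
Then $J_{j,n}=T^{j-1}X_{n-j+1}$. Hence the difference between $\frac1n\sum_{j\le n}J_{j,n}$ and $\frac1n\sum_{j\le n}T^{j-1}X_\infty$ tends to zero. By the mean ergodic theorem, $g_n\dv V_n$ converges to some $\kappa\in\mathcal H$. Since $\tau(g_n\dv V_n)=\tau^e(V_n(g_n))$, we get $\E\,\tau(\kappa)=\kappa_0\neq0$ from \eqref{moments}.

\emph{\textsc{Step 3} - Moment estimates.}

Let $c:\cS\to L^2(M^e)$ have mean zero, and put $K=\max_u\|\gamma(u)\|$. Write $d_j$ and $d_j'$ for the increments of $\Sigma_n(c)$ and $C_n$. Then
\[ \Sigma_n(c)C_n^*=\sum_{j\le n}d_j(d_j')^*+\sum_{j\le n}\Sigma_{j-1}(c)(d_j')^*+\sum_{j\le n}d_jC_{j-1}^*. \]
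The last two sums are sums of martingale differences, each with expected squared $L^2$-norm at most $nK^2\max_u\|c(u)\|_2^2$. For the third sum, this follows from $\|d_jC_{j-1}^*\|_2=\|c(u_j)C_{j-1}^*\|_2$, the independence of $u_j$ and $C_{j-1}$, and \eqref{moments}. Therefore
\[ \E\big\|\tfrac1n\Sigma_n(c)C_n^*\big\|_2^2\le9K^2\max_u\|c(u)\|_2^2. \]

If $c$ takes its values in $M^e$, then both martingales have bounded increments. By the noncommutative Burkholder--Gundy inequality \cite{PX97}, their norms in $L^8(L^\infty(\Omega)\ovt M^e)$ are $O(\sqrt n)$. H\"older's inequality then gives a constant $K_c\ge1$ such that $\E\|\frac1n\Sigma_n(c)C_n^*\|_4^4\le K_c$ for all $n$.

Choose functions $c_i:\cS\to M^e$ with mean zero and $\max_u\|b(u)-c_i(u)\|_2\le2^{-i}$. The random variables
\[ \Phi_n=\sum_{i\ge1}\Big(2^i\big\|\tfrac1n\Sigma_n(b-c_i)C_n^*\big\|_2^2+2^{-i}K_{c_i}^{-1}\big\|\tfrac1n\Sigma_n(c_i)C_n^*\big\|_4^4\Big) \]
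satisfy $\E\,\Phi_n\le9K^2+1$.

\emph{\textsc{Step 4} - Choice of a sample.}

By Step 2 and \eqref{moments}, there is a subsequence along which, almost surely, $g_n\dv V_n\to\kappa$ and $\|C_n/n\|_2\to0$. By Fatou's lemma, $\liminf\Phi_n<\infty$ almost surely along this subsequence. Fix a point of $\Omega$ with these properties at which $\kappa\ne0$, and pass to a further subsequence on which $\Phi_n$ is bounded.

Then (2) holds. Property (1) holds because $C_n/n$ is bounded in operator norm and tends to zero in $L^2$. For every $i$, the sequence $\frac1n\Sigma_n(b)C_n^*$ is within $O(2^{-i/2})$, in $L^2$, of a sequence bounded in $L^4$. So (3) follows from \eqref{Vngn}. Finally, we divide $V_n$ and $\kappa$ by $\|\kappa\|_2$.
\end{proof}

\subsection*{Compression to a corner}

\begin{prop}\label{corner}
For every $\varepsilon>0$, there exist an integer $k$, a projection $p\in M$ of trace $1/k$, an element $\nu=\nu^\dagger\in(p\otimes p)(M\odot M^{\op})$, an operator norm bounded sequence of self-adjoint elements $F_n\in D$, and vector fields $V_n$ on $D$ such that
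\begin{enumerate}
\item $\|V_n(y)\|_2\to0$ for every $y\in D$.
\item The sequences $(\dv V_n)$ and $(V_n(F_n))$ are equi-integrable.
\item For all $n$, we have
\[ \|\nu V_n(F_n)\nu^*-p\otimes p\|_2\le\varepsilon/k,\qquad\|\nu\sh(\dv V_n-F_n)\|_2\le\varepsilon/k. \]
\end{enumerate}
\end{prop}
\begin{proof}
It suffices to obtain (3) with $5\varepsilon$ in place of $\varepsilon$.

\emph{\textsc{Step 1} - Choice of $F_n$ and $V_n$.}

Take $g_n$ and $\kappa$ from Proposition \ref{words}, and denote its vector fields by $U_n$. Choose $z\in D$ with $\|z\|_2=1$ and $\|z-\kappa\|_2<\varepsilon/2$, and put $x_n=g_n^*z$. There is $\lambda_n\in\{1,i\}$ such that $t_n=\|\lambda_nx_n+\overline{\lambda}_nx_n^*\|_2\ge1$. Define
\[ F_n=t_n^{-1}(\lambda_nx_n+\overline\lambda_nx_n^*),\qquad V_n=t_n^{-1}(\lambda_nU_n+\overline\lambda_nU_n^\dagger). \]
Properties (1) and (2) follow from Proposition \ref{words} and the Leibniz rule. Put $A_n=V_n(F_n)$, $\zeta_n=\dv V_n-F_n$ and $R=\sup_n\|A_n\|_2$. After removing finitely many terms, we have $\|\zeta_n\|_2\le\varepsilon$. Since $\|F_n\|_2=1$, we also have
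\[ |\tau^e(A_n)-1|=|\tau(F_n\zeta_n)|\le\varepsilon. \]

\emph{\textsc{Step 2} - Random choice of $\nu$.}

Fix $k\ge2R/\varepsilon$, a unital copy of $M_k(\C)$ in $M$, and a minimal projection $p$ of this copy. Let $\mathcal K\subset\mathcal U(M_k(\C))$ be the finite group of monomial matrices whose non-zero entries lie in $\{\pm1,\pm i\}$. Choose $\mu$ as in \eqref{gap} with $\theta R\le\varepsilon/k$. Let $a=vw$, where $v$ is uniform in $\mathcal K$ and $w$ is independent of $v$ with law $\mu$. Let $a'$ be an independent copy of $a$. Put
\[ q=p\otimes p,\qquad G=a\otimes(a')^*,\qquad H=2^{-1/2}q(G+G^\dagger). \]
Then $H^\dagger=H$, and $G^\dagger$ has the same law as $G$. Replacing $a$ by $ia$ preserves its law and replaces $(G,G^\dagger)$ by $(iG,-iG^\dagger)$. So $\E H=0$, and the mixed terms in $G$ and $G^\dagger$ vanish in the expectations below. Since $\E(a^*pa)=1/k$, we get for all $\zeta\in L^2(M)$ and $A\in L^2(M^e)$
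\[ \E(H^*H)=k^{-2},\quad\E\|H\sh\zeta\|_2^2=k^{-2}\|\zeta\|_2^2,\quad\E(HAH^*)=q\,\E(GAG^*)\,q. \]
Applying \eqref{gap} on each tensor leg gives $\|\E(GAG^*)-\tau^e(A)\|_2\le\theta\|A\|_2$. As $\|q\|_2=1/k$, it follows that
\[ \|\E(HA_nH^*)-q\|_2\le2\varepsilon/k. \]

Take $r\ge4R^2k^2/\varepsilon^2$ independent copies $H_1,\dots,H_r$ of $H$ and put $\nu=r^{-1/2}\sum_lH_l$. Then $\E\|\nu\sh\zeta_n\|_2^2\le\varepsilon^2/k^2$, and
\[ \nu A_n\nu^*=\frac1r\sum_lH_lA_nH_l^*+\frac1r\sum_{l<m}(H_lA_nH_m^*+H_mA_nH_l^*). \]
The first term has mean $\E(HA_nH^*)$ and variance at most $4R^2/r\le\varepsilon^2/k^2$. The summands of the second term are pairwise orthogonal in expectation, and $\E\|H_lA_nH_m^*\|_2^2=k^{-4}\|A_n\|_2^2$ for $l\neq m$. So the expected squared norm of the second term is at most $2R^2k^{-4}\le\varepsilon^2/k^2$. Altogether,
\[ \E\big(\|\nu A_n\nu^*-q\|_2^2+\|\nu\sh\zeta_n\|_2^2\big)\le17\varepsilon^2/k^2. \]
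Thus, for each $n$, some value of $\nu$ makes both norms at most $5\varepsilon/k$. Since $\nu$ takes finitely many values, one of them works for infinitely many $n$. We pass to this subsequence.
\end{proof}

\section{Absorption of free noise}

We keep $M$ and $D$ as in Section 4. Let $\mathsf H$ be a separable infinite-dimensional real Hilbert space and $(s(h))_{h\in\mathsf H}$ the associated semicircular process. We work in
\[ \widetilde M=M\ast W^*(s(h)\mid h\in\mathsf H). \]

\begin{defs}
A \emph{noisy family} is a family $Y=(y_i+s(h_i))_{i\in I}$ where
\begin{itemize}
\item $(h_i)_{i\in I}$ is an orthonormal family in $\mathsf H$ with infinite-dimensional orthogonal complement.
\item The $y_i$ are self-adjoint elements of $D$, all but finitely many of which are zero.
\end{itemize}
An \emph{enlargement} of $Y$ is a noisy family containing $Y$ as a subfamily. A \emph{noisy algebra} is a von Neumann algebra of the form $W^*(Y)$.
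\end{defs}

The noise allows us to modify a vector field which is small on the $y_i$ into one which vanishes on all of $W^*(Y)$.

\begin{lem}\label{mask}
Let $Y$ be a noisy family and $h\in\mathsf H$ a unit vector orthogonal to all the $h_i$. Let $V$ be a vector field on $D$, $F\in D$ a self-adjoint element and $\sigma>0$. Put
\[ \eta=\dv V-\sum_is(h_i)[V(y_i)]. \]
Then $(\eta,V(F))$ is a Stein pair for $F+\sigma s(h)$ over $W^*(Y)$. Moreover $\|\eta-\dv V\|_2\le\sum_i\|V(y_i)\|_2$.
\end{lem}
\begin{proof}
Consider the algebraic free product of $D$ with the polynomials in $s(h)$ and the $s(h_i)$. Extend $V$ to it by sending the semicircular variables to zero, and let $\partial_i$ be the free difference quotient with respect to $s(h_i)$. By Lemma \ref{extension} and \eqref{ibp}, the derivation
\[ \widehat V(w)=V(w)-\sum_i\partial_i(w)V(y_i) \]
has divergence $\eta$. It vanishes on every $y_i+s(h_i)$ and sends $F+\sigma s(h)$ to $V(F)$. This gives the Stein identity for coefficients which are polynomials in $Y$, and that is enough. The estimate holds because $\xi\mapsto s(h_i)[\xi]$ is isometric.
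\end{proof}

\begin{prop}\label{fresh}
Let $Y$ be a noisy family, $m\ge1$ and $\varepsilon>0$. There exist an enlargement $Y'$ of $Y$ and a standard semicircular family $W_1,\dots,W_m\in W^*(Y')$, free from $W^*(Y)$, such that $\|W_i-E_M(W_i)\|_2\le\varepsilon$ for all $i$.
\end{prop}
\begin{proof}
We prove this with $8\varepsilon$ in place of $\varepsilon$. Take $k,p,\nu,F_n,V_n$ from Proposition \ref{corner}, and matrix units $(e_{ab})_{a,b\le k}$ in $M$ with $e_{11}=p$.

\emph{\textsc{Step 1} - Moving the matrix units and $\nu$ into a noisy algebra.}

Adding to $Y$ a generator $y/\sigma+s(h)$ puts $y+\sigma s(h)$ in the generated algebra. Adding two generators of the form $s(h)$ makes this algebra a free product with $\cL(\F_2)$, hence a $\mathrm{II}_1$ factor. Since $D$ is dense, there is thus a sequence of enlargements of $Y$ generating $\mathrm{II}_1$ factors $N_j$ such that $\|x-E_{N_j}(x)\|_2\to0$ for all $x\in M$.

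Matrix units in an ultraproduct of $\mathrm{II}_1$ factors lift to matrix units. So, along a subsequence, there are unital systems of matrix units in $N_j$ which converge to $(e_{ab})$ in $L^2$. Denote such a system by $(\tilde e_{ab})$ and put
\[ \tilde p=\tilde e_{11},\qquad\tilde\nu=(\tilde p\otimes\tilde p)\,(E_{N_j}\otimes E_{N_j})(\nu)\in N_j\odot N_j^{\op}. \]
Then $\tilde\nu^\dagger=\tilde\nu$. By \eqref{equi}, we can fix $j$ so large that, for all $n,a,b$,
\begin{gather}
\|\tilde\nu V_n(F_n)\tilde\nu^*-\tilde p\otimes\tilde p\|_2\le2\varepsilon/k,\qquad\|\tilde\nu\sh(\dv V_n-F_n)\|_2\le2\varepsilon/k,\label{tilde1}\\
\|\tilde e_{a1}(\tilde\nu\sh F_n)\tilde e_{1b}-e_{a1}(\nu\sh F_n)e_{1b}\|_2<\varepsilon k^{-4}.\label{tilde2}
\end{gather}
Let $Y^0$ be the corresponding enlargement of $Y$.

\emph{\textsc{Step 2} - One semicircular element in the corner.}

Let $Y^1=(y_i+s(h_i))_i$ be any enlargement of $Y^0$ and put $P=W^*(Y^1)$. In the orthogonal complement of the $h_i$, choose a unit vector $h$ and a copy of $L^2(\R_+,\R)$ orthogonal to $h$, leaving an infinite-dimensional subspace unused. Let $Q$ be generated by $M$, the $s(h_i)$ and $s(h)$.

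Apply Lemma \ref{mask} to $V_n$ and $F=F_n+\sigma s(h)$, and write $(\eta,A)$ for the resulting Stein pair over $P$. Since $\sum_i\|V_n(y_i)\|_2\to0$, we can take $n$ large and then $\sigma$ small so that
\begin{equation}\label{tilde3}
\|\tilde\nu\sh(\eta-F)\|_2\le3\varepsilon/k
\end{equation}
and so that \eqref{tilde2} still holds with $F$ in place of $F_n$ in the first term. Put
\[ F'=\sqrt k\,\tilde\nu\sh F,\qquad\eta'=\sqrt k\,\tilde\nu\sh\eta,\qquad A'=\tilde\nu A\tilde\nu^*. \]
By \eqref{sharp}, $F'$ is a self-adjoint element of $\tilde pQ\tilde p$.

We claim that $(\eta',A')$ is a Stein pair for $F'$ over $\tilde pP\tilde p$. Given $f\in(\tilde pP\tilde p)\langle X\rangle$, apply the Stein identity for $F$ to the polynomial $\tilde\nu^*\sh f(\sqrt k\,\tilde\nu\sh X)\in P\langle X\rangle$. Its difference quotient at $F$ is $\sqrt k\,\tilde\nu^*\partial f(F')\tilde\nu$. Using \eqref{sharp}, we obtain
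\[ \tau\big(f(F')(\tilde\nu\sh\eta)\big)=\sqrt k\,\tau^e\big(\partial f(F')A'\big). \]
The normalized traces of the corners are $k\tau$ and $k^2\tau^e$, so multiplication by $k^{3/2}$ proves the claim.

By \eqref{tilde1} and \eqref{tilde3}, we have $\|A'-\tilde p\otimes\tilde p\|_{2,\tilde p}\le2\varepsilon$ and $\|\eta'-F'\|_{2,\tilde p}\le3\varepsilon$. By Lemma \ref{matrix}, the process $\sqrt k\,\tilde p\,s(1_{[0,t]})\,\tilde p$ is a free Brownian motion in $\tilde p\widetilde M\tilde p$, free from $\tilde pQ\tilde p$. Theorem \ref{filter} now gives a standard semicircular element $W\in\tilde p\widetilde M\tilde p$, free from $\tilde pP\tilde p$, with
\[ \|W-F'\|_{2,\tilde p}\le7\varepsilon. \]
Enlarge $Y^1$ by adding $F_n/\sigma+s(h)$ and the semicircular elements attached to an orthonormal basis of $L^2(\R_+,\R)$. By Theorem \ref{filter}, the algebra generated by this enlargement contains $W$.

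\emph{\textsc{Step 3} - Conclusion.}

Starting from $Y^0$, apply Step 2 successively $mk^2$ times, each time to the enlargement just obtained. Each new semicircular element is free from an algebra which contains $\tilde pW^*(Y^0)\tilde p$ and all the previous ones. So we get an enlargement $Y'$ and a standard semicircular family $(W_i^\alpha)_{i\le m,\,\alpha\le k^2}$ in $\tilde pW^*(Y')\tilde p$, free from $\tilde pW^*(Y^0)\tilde p$.

Define $W_i$ by \eqref{entries}, with the matrix units $\tilde e_{ab}$. By Lemma \ref{matrix}, $(W_i)_{i\le m}$ is a standard semicircular family free from $W^*(Y^0)\supset W^*(Y)$. Replacing each $W_i^\alpha$ by the corresponding $F'$ moves $W_i$ by at most $7\varepsilon$ in $L^2$. By \eqref{tilde2}, each of the $k^4$ terms of the resulting sum is within $\varepsilon k^{-4}$ of $M$. Hence $\|W_i-E_M(W_i)\|_2\le8\varepsilon$.
\end{proof}

For a finite tuple $X$ in $\widetilde M$, put $\Delta(X)=\|X-E_M(X)\|_2$.

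\begin{lem}\label{push}
Let $X$ be a finite self-adjoint tuple in a noisy algebra and let $\varepsilon>0$. Then some noisy algebra contains a self-adjoint tuple $X'$ with the same joint distribution as $X$ such that
\[ \Delta(X')\le\varepsilon,\qquad\|E_M(X')-E_M(X)\|_2\le\Delta(X)+\varepsilon. \]
\end{lem}
\begin{proof}
We prove this with $4\varepsilon$ in place of $\varepsilon$. Let $X$ lie in $W^*(Y)$, where $Y=(y_i+Z_i)_{i\in I}$ and $Z_i=s(h_i)$. Choose a finite set $J\subset I$ outside of which $y_i=0$, and a tuple $f$ of polynomials in the variables indexed by $J$, such that $\|X-f(Y)\|_2\le\varepsilon$. By freeness, $E_M(f(y+Z))=g(y)$ for some tuple $g$ of polynomials in the same variables. We have
\begin{equation}\label{fg}
\|E_M(X)-g(y)\|_2\le\varepsilon,\qquad\|f(y+Z)-g(y)\|_2\le\Delta(X)+\varepsilon.
\end{equation}

For $0<t<1$, apply Proposition \ref{fresh} to the noisy family $(y_i/t+Z_i)_{i\in I}$. We get a noisy algebra which contains $y+tZ$ and a standard semicircular family $W=(W_i)_{i\in J}$, free from $W^*(y+tZ)$, with $\Delta(W)\le t$. In this algebra, define
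\[ Y^t_i=y_i+tZ_i+\sqrt{1-t^2}\,W_i\quad(i\in J),\qquad Y^t_i=Z_i\quad(i\notin J). \]

The joint distribution of $(y+tZ,W)$ does not change if we replace $W$ by a standard semicircular family $Z'$ which is free from both $M$ and $Z$ together. This has two consequences. First, $Y^t$ has exactly the same joint distribution as $Y$. Hence there is a trace preserving isomorphism from $W^*(Y)$ onto $W^*(Y^t)$ which sends $Y$ to $Y^t$. The image $X^t$ of $X$ satisfies $\|X^t-f(Y^t)\|_2\le\varepsilon$. Second,
\[ \|f(Y^t)-g(y+tZ)\|_2=\big\|f\big(y+tZ+\sqrt{1-t^2}\,Z'\big)-g(y+tZ)\big\|_2, \]
and this tends to $\|f(y+Z)-g(y)\|_2$ as $t\to0$. By \eqref{fg}, for small $t$ we have $\|X^t-g(y)\|_2\le\Delta(X)+3\varepsilon$, and therefore
\[ \|E_M(X^t)-E_M(X)\|_2\le\Delta(X)+4\varepsilon. \]

Finally, a polynomial is $L^2$-Lipschitz on operator norm bounded sets, and $\|W_i\|=2$. So $\|f(Y^t)-f(y+E_M(W))\|_2\to0$ as $t\to0$. Since $f(y+E_M(W))$ lies in $M$, we get $\Delta(X^t)\le2\varepsilon$ for small $t$. Take $X'=X^t$.
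\end{proof}

\begin{proof}[Proof of Theorem \ref{solid-main}]
\makeatletter\def\@currentlabel{A}\makeatother\label{solid-main}
Realize $s$ by an orthonormal family of $d$ vectors of $\mathsf H$. The tuple $X_0=y+\sigma s$ lies in a noisy algebra, and we have $E_M(X_0)=y$ and $\Delta(X_0)=\sigma\sqrt d$. By Lemma \ref{push}, there are tuples $X_n$, $n\geq1$, all with the same joint distribution as $X_0$, such that
\[ \Delta(X_n)\le2^{-n-1}\varepsilon,\qquad\|E_M(X_n)-E_M(X_{n-1})\|_2\le\Delta(X_{n-1})+2^{-n-1}\varepsilon. \]
The operator norms of the entries of $X_n$ do not depend on $n$. Hence $E_M(X_n)$ converges in $L^2$ to a self-adjoint tuple $x\in M^d$, and $\|x-y\|_2\le\sigma\sqrt d+\varepsilon$. We also have $\|X_n-x\|_2\to0$. So $x$ has the same joint distribution as $X_0$.

For $d=2$ and $y=0$, the tuple $x$ is a free pair of semicircular elements, and it generates a unital copy of $\cL(\F_2)$ in $M$.
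\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
Let $\Lambda\lhd\Gamma$ be the subgroup of elements with finite conjugacy class. It is amenable. By \cite{CG86}, a group with an infinite amenable normal subgroup has vanishing $\ell^2$-Betti numbers. Hence $\Lambda$ is finite and $\Gamma$ is non-amenable. We have $\beta_1^{(2)}(\Gamma/\Lambda)=|\Lambda|\,\beta_1^{(2)}(\Gamma)>0$, so $\Gamma/\Lambda$ has an unbounded cocycle into its regular representation \cite{BV97,PT11}. We view it as an unbounded cocycle $c:\Gamma\to\ell^2(\Gamma)$ whose values are $\Lambda$-invariant functions.

Let $N=\cL(\Gamma)$, with canonical unitaries $u_g$. Define an isometry $j:\ell^2(\Gamma)\to L^2(N^e)$ by $j(\xi)=\sum_h\xi(h)\,u_h\otimes u_h^*$. Then $V(u_g)=j(c(g))\cdot u_g$ defines a derivation on $\C[\Gamma]$. We have $\tau^e(V(u_g))=c(g)(e)\tau(u_g)=0$ for all $g$, because $c(e)=0$. So $V$ is a vector field.

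The center of $N$ is contained in $\C[\Lambda]$. Let $z$ be a minimal central projection. Then $z\otimes z$ is central in $N^e$ and $V(z)(z\otimes z)=0$. By Lemma \ref{module}, $\delta(x)=V(x)(z\otimes z)$ is a vector field on $\C[\Gamma]z$ with values in $L^2((Nz)^e)$. For a $\Lambda$-invariant $\xi\in\ell^2(\Gamma)$, we have
\[ \|(z\otimes z)j(\xi)\|_2^2=\sum_{h,h'\in\Gamma}\xi(h)\overline{\xi(h')}\,|\tau(zu_hu_{h'}^*)|^2=\tau(z)\|\xi\|_2^2. \]
Thus $\delta$ is unbounded on the unitaries $u_gz$, and it is not inner.

The representation $g\mapsto u_g\otimes u_g^*$ on $L^2(N^e)$ is a multiple of the regular representation. Since $\Gamma$ is non-amenable, $\C[\Gamma]z$ contains a non-amenability set. So Theorem \ref{main} applies to each of the finitely many factors $Nz$, and we embed $\cL(\F_2)$ diagonally in their direct sum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{entropy}]
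Put $M=W^*(x_1,\dots,x_n)$ and $P=W^*(x_2,\dots,x_n)$. Both assumptions pass to subtuples. Each of them implies, for at least two variables, that the generated algebra is a $\mathrm{II}_1$ factor without property Gamma (\cite{Da10} for $\Phi^*$ and \cite{Vo96} for $\chi$). So $M$ and $P$ are non-amenable $\mathrm{II}_1$ factors.

We first show that it is enough to find a Stein pair $(\eta,A)$ for $x_1$ over $P$ with $A\ne0$. If $f\in P\langle X\rangle$ satisfies $f(x_1)=0$, the Stein identity for $gfh$ gives
\[ \tau^e\big((g(x_1)\otimes h(x_1))\,\partial f(x_1)A\big)=0 \]
for all $g,h\in P\langle X\rangle$. Hence $\partial f(x_1)A=0$. Therefore $\delta(f(x_1))=\partial f(x_1)A$ is a well-defined vector field on the algebra generated by $P$ and $x_1$. The factor $P$ contains a non-amenability set. This is also a non-amenability set for $M$, because $L^2(M^e)$ is contained in a multiple of the coarse $P$-$P$-bimodule. Since $\delta$ is non-zero and vanishes on $P$, it is not inner. So Theorem \ref{main} applies.

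If $\Phi^*$ is finite, we take $A=1$ and let $\eta$ be the conjugate variable of $x_1$.

Suppose now that $\chi(x)>-\infty$ and fix $R\ge\max_i\|x_i\|$. The self-adjoint $n$-tuples in $M$ whose entries have norm at most $R$ form a complete metric space $\mathcal X$ for the $L^2$-distance. On $\mathcal X$, the function $\chi$ is upper semicontinuous and bounded above \cite{Vo94}. By Ekeland's variational principle, there is $x'\in\mathcal X$ with $\chi(x')>-\infty$ such that
\[ \forall x''\in\mathcal X,\quad\chi(x'')\le\chi(x')+\|x''-x'\|_2. \]
Since $W^*(x')\subset M$, we may replace $x$ by $x'$, and change $M$ and $P$ accordingly.

Put $w=R^2-x_1^2$. It is non-zero, because $\chi(x_1)>-\infty$ implies that the law of $x_1$ has no atoms. We have $w^2\le8R^3(R\pm x_1)$. So for every self-adjoint polynomial $f$, the tuple
\[ x(t)=(x_1+twf(x)w,\,x_2,\dots,x_n) \]
lies in $\mathcal X$ when $|t|$ is small. Let $\partial_1$ be the free difference quotient in the first variable. Voiculescu's infinitesimal change of variables formula \cite{Vo97} states that the derivative of $\chi(x(t))$ at $t=0$ is $\tau^e(\partial_1(wfw)(x))$. Hence
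\[ \big|\tau^e(\partial_1(wfw)(x))\big|\le\|wf(x)w\|_2. \]
By the Leibniz rule, there is a constant $C$ such that
\[ \big|\tau^e\big(\partial_1f(x)(w\otimes w)\big)\big|\le C\|f(x)\|_2, \]
first for self-adjoint $f$ and then, after increasing $C$, for all $f$. The Riesz representation theorem gives $\eta\in L^2(M)$ such that $(\eta,w\otimes w)$ is a Stein pair for $x_1$ over $P$. This completes the proof.
\end{proof}

\end{document}
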